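\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,enumerate,colonequals}
\usepackage{hyperref}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Berk}{\mathbf{P}}
\newcommand{\Kbar}{{\overline{K}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Splitting of primes in finitely ramified iterated extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a postcritically finite rational function over a number field $K$, and let $a \in \PP^1(K)$ have infinitely many iterated preimages.
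The fields $K(f^{-n}(a))$ form a tower in which only finitely many primes ramify.
We prove that no finite prime splits completely in such a tower: at every finite prime, the local degree grows at least linearly in~$n$.
The main step is a nonarchimedean version of Fatou's theorem on attracting fixed points.
It states that in characteristic~$0$, a rational function whose Berkovich Julia set consists of classical points has a critical point with infinite orbit in the basin of its attracting fixed point.
\end{abstract}

\maketitle

\section{Introduction}\label{S:introduction}

\subsection{Iterated extensions}

Let $K$ be a field, and let $f \in K(z)$ have degree $d \ge 2$.
Write $f^n$ for the $n$th iterate of $f$.
A point $a \in \PP^1(K)$ is \defi{exceptional} if its backward orbit $\bigcup_{n \ge 0} f^{-n}(a)$ is finite.
Given a nonexceptional point $a$, put
\[
K_n \colonequals K(f^{-n}(a)), \qquad K_\infty \colonequals \bigcup_{n \ge 0} K_n.
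\]
The \defi{postcritical set} of $f$ is the union of the forward orbits of the critical values.
If it is finite, then $f$ is \defi{postcritically finite}.

Suppose that $K$ is a number field.
Aitken, Hajir, and Maire \cite{AHM} showed that if $f$ is a postcritically finite polynomial, then only finitely many primes ramify in $K_\infty$.
They proposed these towers as a tool for studying extensions with restricted ramification.
The result was extended to rational functions in \cite{CH}, and the converse was proved in \cite{Bridy}.
Thus $K_\infty/K$ is finitely ramified exactly when $f$ is postcritically finite.

The usual way to build an asymptotically good tower of global fields is to combine finite ramification with a completely split prime (see the introduction to \cite{DPZ}).
Each of these features occurs in iterated extensions, and in positive characteristic they can occur together.

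\begin{example}\label{E:split}
Let $K=\Q$ and $f(z)=z^2-1/16$.
By \cite[Theorem~1.3(a)]{AHPW}, the backward orbit of any $a \in \Q$ generates a finite extension of $\Q_2$.
So for large $m$, the primes of $K_m$ above $2$ split completely in $K_\infty$.
This $f$ is not postcritically finite.
\end{example}

\begin{example}\label{E:Carlitz}
Let $K=\F_2(t)$ and $f(z)=z^2+tz$ and $a=0$.
The only critical point is the fixed point $\infty$.
The fields $K_n$ are torsion fields of the Carlitz module.
They are ramified only at $t=0$, and the place $t=\infty$ splits completely in all of them \cite[Chapter~12]{Rosen}.
\end{example}

\subsection{Splitting of primes}

Can a finite prime split completely in a finitely ramified iterated extension of a \emph{number field}?
To our knowledge, this has been decided only under extra hypotheses on the map or the prime.
For polynomials, the decomposition of unramified primes is described in \cite[\S5]{AHM} by means of finite graphs.
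Feiner \cite{Feiner} proved infinite wild ramification above $p \mid d$ for postcritically finite polynomials with potential good reduction.
Hamblen and Jones \cite{HJ} found classes of maps whose towers contain infinitely many roots of unity, which also prevents splitting.
The difficult primes are those of bad reduction and residue characteristic at most $d$.

We show that the answer is no, for every map and every prime.

\begin{theorem}\label{T:main}
Let $K$ be a number field, let $f \in K(z)$ be postcritically finite of degree $d \ge 2$, and let $a \in \PP^1(K)$ be nonexceptional.
Let $v$ be a finite place of $K$, of residue characteristic $p$.
\begin{enumerate}[\upshape (a)]
\item \label{I:linear}
There exists $c>0$ such that the local degree of $K_n/K$ at $v$ is at least $cn$ for all $n$.
In particular, no finite place of any $K_m$ splits completely in $K_\infty$.
\item \label{I:tame}
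If $p>d$, then the residue fields of $K_\infty$ above $v$ are infinite.
\item \label{I:proportion}
For each $D \ge 1$, the number of solutions to $f^n(z)=a$ having degree at most $D$ over $K_v$, counted with multiplicity, is $o(d^n)$ as $n \to \infty$.
\end{enumerate}
\end{theorem}

Bombieri and Zannier \cite{BZ} proved that the Weil height has a gap above $0$ on algebraic numbers whose local degrees at a given prime are bounded.
Baker and Petsche \cite{BP} proved an analogue for elliptic curves.
These results concern the canonical heights $\hat h_f$ of power maps and Latt\`es maps.
Fili and Miner \cite{FM} and Pottmeyer \cite{Pottmeyer} obtained such a gap for other maps, under a hypothesis on the Julia set or on the periodic points.
For postcritically finite maps, no further hypothesis is needed.

\begin{theorem}\label{T:heights}
Let $K$, $f$, and $v$ be as in Theorem~\ref{T:main}, and let $D \ge 1$.
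Then there exists $\epsilon>0$ such that only finitely many $\alpha \in \PP^1(\Kbar)$ satisfy both $\hat h_f(\alpha)<\epsilon$ and $[K(\alpha)_w:K_v] \le D$ for all $w \mid v$.
\end{theorem}

\subsection{Local results}

Over $\C$, a theorem of Fatou states that every attracting cycle attracts a critical point.
Over $\C_p$ this is false, as the fixed point $1$ of $z^p$ shows.
Benedetto, Ingram, Jones, and Levy \cite[Theorem~1.2]{BIJL} proved that a fixed point whose multiplier $\lambda$ satisfies $0<|\lambda|<\min_{1 \le m \le d}|m|^d$ attracts a critical point with infinite orbit.
Rivera-Letelier \cite{RL26} improved this criterion for longer cycles, and found the sharp bound on the multiplier that forces a cycle to attract some critical point.
These criteria do not produce an infinite critical orbit when $\lambda=0$, or when $p \le d$ and $|\lambda|$ is close to $1$.
We must cover both cases, so we replace the condition on the multiplier by a condition on the Julia set.

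\begin{theorem}\label{T:Fatou}
Let $C$ be an algebraically closed field of characteristic~$0$, complete with respect to a nontrivial nonarchimedean absolute value.
Let $f \in C(z)$ have degree at least~$2$.
Suppose that the Berkovich Julia set of $f$ is contained in $\PP^1(C)$.
Then $f$ has an attracting fixed point that attracts a critical point with infinite forward orbit.
\end{theorem}

The hypothesis cannot be weakened to the existence of an attracting basin whose boundary is a Cantor set: see Example~\ref{E:Cantor}.
The Julia set controls the growth of the local tower as follows.

\begin{theorem}\label{T:local}
Let $L$ be a finite extension of $\Q_p$, let $f \in L(z)$ have degree at least~$2$, and let $a \in \PP^1(L)$ be nonexceptional.
Let $L_n \colonequals L(f^{-n}(a))$.
If the Berkovich Julia set of $f$ is not contained in $\PP^1(\C_p)$, then there exists $c>0$ such that one of the following holds:
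\begin{enumerate}[\upshape (a)]
\item the ramification index of $L_n/L$ is at least $cn$ for all $n$;
\item the residue degree of $L_n/L$ is at least $cn$ for all $n$.
\end{enumerate}
\end{theorem}

The linear rate in Theorem~\ref{T:local} is optimal (Example~\ref{E:sharp}).
We do not know whether it is optimal for postcritically finite maps.

\subsection{Outline of the paper}

Section~\ref{S:lemmas} collects estimates on disks and the facts we need about the Berkovich line.
Section~\ref{S:classical} proves Theorem~\ref{T:Fatou}.
The idea is to study the reciprocal of the logarithmic derivative of the Koenigs or B\"ottcher coordinate at the fixed point.
If the basin contains no infinite critical orbit, then this function has no finite pole in the basin.
We show that it is also bounded near the Julia set, and this forces it to be a polynomial of degree~$1$.
Section~\ref{S:nonclassical} proves Theorem~\ref{T:local}, and Section~\ref{S:global} deduces Theorems \ref{T:main} and~\ref{T:heights}.
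Section~\ref{S:examples} gives examples showing the limits of these results.

\section{General lemmas}\label{S:lemmas}

In this section and the next, $C$ is as in Theorem~\ref{T:Fatou}.

\subsection{Disks}

For $w \in C$ and $r \in |C^\times|$, let $D(w,r)$ and $D^-(w,r)$ be the closed and open disks in $C$ with center $w$ and radius $r$.
The residue field of $C$ is infinite, so $D(w,r)$ is not covered by finitely many open disks of radius $r$.
In particular, it is not compact.

For a nonzero rational function $g=c\prod_y (z-y)^{m_y}$ and a real number $r>0$, define
\[
\|g\|_{w,r} \colonequals |c| \prod_y \max\{r,|y-w|\}^{m_y}.
\]
This is an absolute value on $C(z)$, and it depends continuously on $r$.
If $r \in |C^\times|$, then $|g(z)|=\|g\|_{w,r}$ for all $z \in D(w,r)$ outside finitely many open disks of radius $r$.
If $g$ has no pole on an annulus $r_1<|z-w|<r_2$, then it has a Laurent expansion $\sum c_i(z-w)^i$ there, and $\|g\|_{w,r}=\max_i |c_i|r^i$ for $r_1<r<r_2$.
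If $g$ has no zero there either, then $\|g\|_{w,r}$ is a monomial in $r$ on this interval.

\begin{lemma}\label{L:disks}
Let $g \in C(z)$ be nonconstant, with no pole on $D \colonequals D(w,r)$.
Write $g=\sum_{i \ge 0} c_i(z-w)^i$, and let $s \colonequals \max_{i \ge 1}|c_i|r^i$.
\begin{enumerate}[\upshape (a)]
\item \label{I:image}
We have $g(D)=D(g(w),s)$, and $\|\phi \circ g\|_{w,r}=\|\phi\|_{g(w),s}$ for all $\phi \in C(z)$.
\item \label{I:subdisk}
Every closed disk contained in $g(D)$ is the image of a closed disk contained in $D$.
\item \label{I:fixed}
If $g(D) \supsetneq D$, then $g$ has a fixed point in $D$.
\end{enumerate}
\end{lemma}

\begin{proof}\hfill
\begin{enumerate}[\upshape (a)]
\item
By its Newton polygon, $g-y$ has a zero in $D$ if and only if $|c_0-y| \le s$.
For the second claim, multiplicativity reduces us to $\phi=z-y$, and then both sides equal $\max\{|c_0-y|,s\}$.
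\item
Choose $w' \in D$ mapping into the given disk.
By~\eqref{I:image}, the radius of $g(D(w',t))$ increases continuously from $0$ to $s$ as $t$ increases from $0$ to $r$.
It is piecewise monomial in $t$, and $|C^\times|$ is divisible, so it attains the given radius at some $t \in |C^\times|$.
\item
Here $s>r$ and $|g(w)-w| \le s$.
By~\eqref{I:image}, the image of $D$ under $g(z)-z$ is $D(g(w)-w,s)$, which contains $0$.\qedhere
\end{enumerate}
\end{proof}

The next lemma is a form of Krasner's Mittag-Leffler estimate.

\begin{lemma}\label{L:principal parts}
Let $g \in C(z)$, and let $B=D^-(w,r)$.
Let $g_B$ be the sum of the principal parts of $g$ at its poles in $B$.
If $|z-w| \ge r$, then
\[
|g_B(z)| \le \|g\|_{w,r}\, \frac{r}{|z-w|}.
\]
\end{lemma}

\begin{proof}
Choose $r_1<r$ such that $g$ has no pole on the annulus $r_1<|z-w|<r$, and let $\sum c_i(z-w)^i$ be its Laurent expansion there.
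Since $g-g_B$ has no pole in $B$, we have $g_B=\sum_{i<0}c_i(z-w)^i$ for $|z-w|>r_1$.
For $r_1<t<r$, we have $|c_i|t^i \le \|g\|_{w,t}$.
Letting $t \to r$ gives $|c_i|r^i \le \|g\|_{w,r}$, and the bound follows.
\end{proof}

\subsection{The Berkovich line}

Let $\Berk$ be the Berkovich projective line over $C$.
It is compact and Hausdorff, and any two points $\xi,\eta$ are joined by a unique arc $[\xi,\eta]$.
The points of $\PP^1(C) \subset \Berk$ are called \defi{classical}, and $\Berk$ induces the usual topology on them.
The nonclassical points form a dense connected subset.
The absolute value $\|\cdot\|_{w,r}$ defines a nonclassical point $\zeta(w,r)$, which is of \defi{type~II} if $r \in |C^\times|$.
An arc between nonclassical points has finite length, and $[\zeta(w,r),\zeta(w,s)]$ has length $|\log(r/s)|$.
A \defi{direction} at $\xi$ is a connected component of $\Berk \setminus \{\xi\}$; it is an open set.

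Let $f \in C(z)$ have degree $d \ge 2$.
It acts continuously on $\Berk$.
Let $J \subset \Berk$ be its Julia set.
We use the following standard results, which are largely due to Rivera-Letelier.
For proofs, see \cite[Chapters 9 and~10]{BR} and \cite[Chapters 4 and 7--9]{Benedetto}, and also \cite{RL03}.

\begin{theorem}\label{T:background}\hfill
\begin{enumerate}[\upshape (a)]
\item \label{I:directions}
For each $\xi \in \Berk$, there is a surjection $f_*$ from the directions at $\xi$ to the directions at $f(\xi)$.
If $U$ is a direction at $\xi$ and $\eta \in U$, then $f$ maps the points of $(\xi,\eta]$ sufficiently near $\xi$ into $f_*U$.
Every classical point of $f_*U$ has a classical preimage in $U$.
\item \label{I:Julia}
The set $J$ is nonempty and compact, satisfies $f^{-1}(J)=J$, and is also the Julia set of each iterate of $f$.
It contains no exceptional point, and it lies in the closure of the backward orbit of each nonexceptional point.
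A classical periodic point lies in $J$ if and only if it is repelling.
\item \label{I:components}
There is a fixed point $b \in \PP^1(C)$ that is not repelling.
Given any such $b$, let $\Omega$ be the component of $\Berk \setminus J$ containing it.
If $b$ is attracting, then every orbit in $\Omega$ converges to $b$, and either $\Omega$ is an open Berkovich disk or its boundary is a Cantor set.
In the latter case, $\Omega$ is called a \defi{basin of Cantor type}.
If $\Omega$ is not a basin of Cantor type, then its boundary contains a periodic point of type~II.
\item \label{I:reduction}
If $C=\C_p$, and $\zeta(0,1)$ is fixed by $f$ and lies in $J$, then the reduction of $f$ has degree at least~$2$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{L:vertices}
Let $L \subset C$ be a discretely valued subfield with uniformizer $\pi$.
Let $\xi$ and $\xi'$ be distinct points of $\Berk$, each having three directions that meet $\PP^1(L)$.
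Then $[\xi,\xi']$ has length at least $\log(1/|\pi|)$.
\end{lemma}

\begin{proof}
Two of the three directions at $\xi$ do not contain $\infty$.
If $y,y_1 \in L$ lie in these two directions, then $\xi=\zeta(y,r)$ with $r=|y-y_1| \in |L^\times|$.
Similarly, $\xi'=\zeta(y',r')$ with $y' \in L$ and $r' \in |L^\times|$.
The length is $\log(s/r)+\log(s/r')$, where $s=\max\{r,r',|y-y'|\}$.
This is a positive multiple of $\log(1/|\pi|)$.
\end{proof}

\section{Classical Julia set}\label{S:classical}

In this section, we assume that $J \subset \PP^1(C)$.
Then $\Berk \setminus J$ is connected, and its boundary has no point of type~II.
By Theorem~\ref{T:background}\eqref{I:components}, there is an attracting fixed point that attracts all of $\Berk \setminus J$.
After conjugating $f$, we may assume that this point is $\infty$.
Then $J$ is a compact subset of $C$, and every point of $C$ with bounded orbit lies in $J$.
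In particular,
\begin{equation}\label{E:repelling}
\textup{every periodic point of $f$ in $C$ is repelling.}
\end{equation}
The poles of $f$ are not in $J$, so we may fix $\rho \in |C^\times|$ such that no disk $D(w,\rho)$ with $w \in J$ contains a pole.
By compactness, there are only finitely many such disks.
Call them $W_1,\ldots,W_h$.

Because of wild ramification, a map that carries a small disk onto a large one may still have a small derivative on all of the disk.
The following lemma uses~\eqref{E:repelling} to bound the derivatives of the iterates away from $0$.

\begin{lemma}\label{L:derivative}
There exists $M>0$ with the following property.
For every $w \in J$ and $\epsilon>0$, there exist $j \ge 0$ and $r \in |C^\times|$ with $r<\epsilon$ such that $f^j$ has no pole on $D(w,r)$, and
\[
f^j(D(w,r))=D(f^j(w),\rho) \qquad\textup{and}\qquad \|(f^j)'\|_{w,r} \ge 1/M.
\]
\end{lemma}

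\begin{proof}
First we define $M$.
Fix $i \in \{1,\ldots,h\}$.
By Theorem~\ref{T:background}\eqref{I:Julia}, each $y \in J$ has an iterated preimage in $W_i$.
So there exist $m \ge 0$ and a closed disk $E \subseteq W_i$ such that $f^m$ has no pole on $E$, and $f^m(E)$ is a disk containing $y$.
Finitely many of the disks $f^m(E)$ cover $J$.
Choose such a finite set of pairs $(m,E)$ for each $i$.
Let $M$ be an upper bound for $|(f^m)'|$ on $E$, and let $\rho'>0$ be a lower bound for the radius of $f^m(E)$, over all the chosen pairs.

Now let $w \in J$.
We define $r_0 \ge r_1 \ge \cdots$ so that $f^j$ maps $D(w,r_j)$ into $D(f^j(w),\rho)$.
Let $r_0=\rho$.
Given $r_j$, the function $f^{j+1}$ has no pole on $D(w,r_j)$, by the choice of $\rho$.
If $f^{j+1}(D(w,r_j))$ has radius at most $\rho$, let $r_{j+1}=r_j$.
Otherwise, choose $r_{j+1}<r_j$ so that $f^{j+1}(D(w,r_{j+1}))$ has radius exactly $\rho$.
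Every point of $\bigcap_j D(w,r_j)$ has bounded orbit, and hence lies in $J$.
Since $J$ is compact, it contains no disk, so $r_j \to 0$.
Thus there exists $j \ge 1$ such that $r \colonequals r_j$ is less than $\min\{r_{j-1},\epsilon,\rho'\}$.
For this $j$, we have $f^j(D(w,r))=D(f^j(w),\rho)=W_i$ for some $i$.

Take a pair $(m,E)$ chosen for this $i$ such that $w \in f^m(E)$.
Since $r<\rho'$, we have $f^m(E) \supsetneq D(w,r)$.
By Lemma~\ref{L:disks}\eqref{I:subdisk}, there is a closed disk $D' \subseteq D(w,r)$ with $f^j(D')=E$.
Then $f^{m+j}(D') \supsetneq D'$, so $f^{m+j}$ has a fixed point $x \in D'$ by Lemma~\ref{L:disks}\eqref{I:fixed}.
By~\eqref{E:repelling} and the chain rule,
\[
1<|(f^{m+j})'(x)| \le M\,|(f^j)'(x)| \le M\,\|(f^j)'\|_{w,r}.\qedhere
\]
\end{proof}

Let $\ell \ge 1$ be the order of the pole of $f$ at $\infty$.
Define rational functions
\[
\theta(z) \colonequals \frac{z f'(z)}{\ell f(z)}
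\qquad\textup{and}\qquad
g_n(z) \colonequals \frac{\ell^n f^n(z)}{(f^n)'(z)} \quad (n \ge 0).
\]
Then $\theta(\infty)=1$ and $g_0(z)=z$.
The chain rule gives
\begin{align}
g_{n+1} &= \frac{g_n}{\theta \circ f^n}, \label{E:product}\\
g_n &= \frac{\ell^j \cdot (g_{n-j} \circ f^j)}{(f^j)'} \qquad \textup{for $0 \le j \le n$.} \label{E:functional}
\end{align}
Since $\infty$ is attracting, every sufficiently large $R \in |C^\times|$ satisfies $J \subset D(0,R)$ and
\begin{equation}\label{E:R}
|z|<|f(z)|<\infty \quad\textup{and}\quad |\theta(z)|=1 \qquad \textup{for all $z \in C$ with $|z|>R$.}
\end{equation}
Fix such an $R$.
We use the convention $|\infty|=\infty$.

\begin{lemma}\label{L:escape}
For each $\epsilon \in |C^\times|$, there exists $N(\epsilon)$ such that $|f^n(z)|>R$ whenever $n \ge N(\epsilon)$ and $z \in C$ satisfies $\dist(z,J) \ge \epsilon$.
\end{lemma}

\begin{proof}
Remove from $\Berk$ the open Berkovich disks of radius $\epsilon$ centered at points of $J$.
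What remains is a compact subset $Y$ of $\Berk \setminus J$ containing all the points $z$ in question.
Let $V \subset \Berk$ be the open neighborhood of $\infty$ defined by $|z|>R$.
The open sets $f^{-n}(V)$ cover $Y$, so finitely many of them do.
By~\eqref{E:R}, a classical orbit that enters $V$ stays in $V$.
\end{proof}

\begin{lemma}\label{L:bounded}
There exists $M'>0$ with the following property.
For every $\epsilon>0$, the set $J$ is covered by finitely many disjoint open disks $D^-(w_i,r_i)$, with $w_i \in J$ and $r_i<\epsilon$, such that
\[
\|g_n\|_{w_i,r_i} \le M' \qquad \textup{for all $i$ and all sufficiently large $n$.}
\]
\end{lemma}

\begin{proof}
Let $w \in J$ and $n \ge N(\rho)$.
For all $z \in D(w,\rho)$ outside finitely many open disks of radius $\rho$, we have both $\dist(z,J) \ge \rho$ and $|\theta(f^n(z))|=\|\theta \circ f^n\|_{w,\rho}$.
So Lemma~\ref{L:escape} and~\eqref{E:R} give $\|\theta \circ f^n\|_{w,\rho}=1$.
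By~\eqref{E:product}, the sequence $\|g_n\|_{w,\rho}$ is therefore eventually constant.
It depends only on the disk $D(w,\rho)$, which is one of $W_1,\ldots,W_h$.
Hence there exists $M_1$ such that $\|g_n\|_{w,\rho} \le M_1$ for all $w \in J$ and $n \ge 0$.

Given $w \in J$ and $\epsilon$, let $j$ and $r$ be as in Lemma~\ref{L:derivative}.
For $n \ge j$, equation~\eqref{E:functional} and Lemma~\ref{L:disks}\eqref{I:image} give
\[
\|g_n\|_{w,r}=\frac{|\ell|^j \, \|g_{n-j}\|_{f^j(w),\rho}}{\|(f^j)'\|_{w,r}} \le M_1M.
\]
Finitely many of the disks $D^-(w,r)$ cover $J$.
Any two of these are disjoint or nested, so the maximal ones form a disjoint cover.
Take $M'=M_1M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Fatou}]
Suppose that every critical point outside $J$ has finite orbit.
The orbits of the other critical points stay in $J$.
So we may assume that $R$ was chosen large enough that the postcritical set is contained in $D(0,R) \cup \{\infty\}$.

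We first locate the poles of $g_n$.
Since $C$ has characteristic~$0$, the function $g_n$ vanishes at every zero and every pole of $f^n$ in $C$.
So if $y \in C$ is a pole of $g_n$, then $y$ is a critical point of $f^n$ and $f^n(y) \ne \infty$.
Then $f^n(y)$ is a finite point of the postcritical set, so $|f^n(y)| \le R$.
By Lemma~\ref{L:escape},
\begin{equation}\label{E:poles}
\textup{if $n \ge N(\epsilon)$, then every pole $y \in C$ of $g_n$ satisfies $\dist(y,J)<\epsilon$.}
\end{equation}
At $\infty$, equation~\eqref{E:product} and $\theta(\infty)=1$ show that $g_n(z)=z+\gamma_n+O(1/z)$ for some $\gamma_n \in C$.

Let $0<\epsilon \le R$, and let the disks $B_i=D^-(w_i,r_i)$ be as in Lemma~\ref{L:bounded}.
Apply~\eqref{E:poles} with $\min_i r_i$ in place of $\epsilon$.
For large $n$, this shows that all finite poles of $g_n$ lie in $\bigcup B_i$, so
\[
g_n(z)=z+\gamma_n+\sum_i (g_n)_{B_i}(z).
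\]
If $z \in C$ and $|z|>R$, then $|z-w_i|>R$ for each $i$.
So Lemmas \ref{L:principal parts} and~\ref{L:bounded} give
\[
|g_n(z)-z-\gamma_n| \le M'\epsilon/R
\]
for large $n$.
The constant $M'$ does not depend on $\epsilon$.
Therefore $g_n(z)-z-\gamma_n \to 0$ as $n \to \infty$.

For the same $z$, the numbers $\theta(f^n(z))$ have absolute value $1$ and tend to $1$.
So~\eqref{E:product} shows that $g_n(z)$ converges.
It follows that $\gamma_n$ converges to some $\gamma \in C$, and that $g_n(z) \to z+\gamma$ for all $z \in C$ with $|z|>R$.
Taking the limit in~\eqref{E:functional} with $j=1$ yields
\[
(z+\gamma)f'(z)=\ell\,(f(z)+\gamma).
\]
This holds for infinitely many $z$, so it is an identity of rational functions.
It says that $(f(z)+\gamma)/(z+\gamma)^\ell$ has derivative $0$.
Thus $f(z)+\gamma=\kappa(z+\gamma)^\ell$ for some $\kappa \in C^\times$.
Then $\ell=d \ge 2$, and $-\gamma$ is a fixed point with multiplier $0$.
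This contradicts~\eqref{E:repelling}.
\end{proof}

\begin{corollary}\label{C:nonclassical}
If $f \in C(z)$ is postcritically finite of degree at least $2$, then its Berkovich Julia set contains a nonclassical point.
\end{corollary}

\section{Nonclassical Julia set}\label{S:nonclassical}

In this section, $C=\C_p$, and $L$, $f$, $a$, and $L_n$ are as in Theorem~\ref{T:local}.
Let $k_n$ be the residue field of $L_n$, and let $\pi_n$ be a uniformizer of $L_n$.
The ramification index of $L_n/L$ is inversely proportional to $\log(1/|\pi_n|)$.

The ramification index and residue degree of $L_n/L$ are nondecreasing in $n$, and a finite extension of $L$ changes them by bounded factors.
So to prove the conclusion of Theorem~\ref{T:local}, we may replace $L$ by a finite extension, $f$ by an iterate, and $a$ by one of its iterated preimages.
We may also change the coordinate over $L$.

\subsection{Periodic points of type II}

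\begin{theorem}\label{T:type II}
If $J$ contains a periodic point of type~II, then the conclusion of Theorem~\ref{T:local} holds.
\end{theorem}

\begin{proof}
A forward orbit meets the backward orbit of $a$ in a finite set: if it meets it at all, then it passes through $a$, and afterwards it is either periodic or disjoint from the backward orbit.
Since the backward orbit of $a$ is infinite, we may therefore assume that $a$ is not in the postcritical set.
We may also assume that the periodic point is fixed and equals $\zeta(0,1)$.
By Theorem~\ref{T:background}\eqref{I:reduction}, the reduction $\bar f \in k_0(z)$ has degree $\delta \ge 2$.

Write $f=[F:G]$, where $F$ and $G$ are binary forms of degree $d$ with integral coefficients, at least one of which is a unit.
Let $y=[y_0:y_1] \in \PP^1(C)$, with $\max\{|y_0|,|y_1|\}=1$.
The form $y_1F-y_0G$ has nonzero reduction, and this reduction is divisible by the form defining $\bar f^{-1}(\bar y)$.
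Hence
\begin{equation}\label{E:lifting}
\textup{the reduction of the multiset $f^{-1}(y)$ contains the multiset $\bar f^{-1}(\bar y)$.}
\end{equation}
In particular, $\bar f^{-n}(\bar a) \subseteq \PP^1(k_n)$ for all $n$.
Let $\bar A \colonequals \bigcup_{n \ge 0} \bar f^{-n}(\bar a)$.

First suppose that $\bar A$ is infinite.
Write $\bar f(z)=\phi(z^q)$, where $\phi$ is separable and $q \ge 1$ is a power of $p$.
If $\deg \phi=1$, then $\bar f$ is injective and permutes the finite set $\PP^1(k_0)$, so $\bar A$ is finite.
Thus $\deg \phi \ge 2$.
Since $k_0$ is finite, the critical values of $\phi$ have finite forward orbits under $\bar f$.
So for some $m$, there is a point of $\bar f^{-m}(\bar a)$ outside these orbits.
This point has $(\deg \phi)^n$ distinct preimages under $\bar f^n$.
Hence $\#k_{m+n}+1 \ge 2^n$ for all $n$, and the residue degree grows at least linearly.

Now suppose that $\bar A$ is finite.
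Since $\bar f^{-1}(\bar A) \subseteq \bar A$, each point of $\bar A$ has exactly one preimage, and $\bar f$ permutes $\bar A$.
After replacing $f$ by an iterate and changing the coordinate, we may assume that $\bar a=0$ and that $\bar f$ vanishes to order $\delta$ at $0$.
Since $a$ is not a critical value, \eqref{E:lifting} provides distinct points $a_1,a_2 \in f^{-1}(a)$ in $D^-(0,1)$.
Fix $n \ge 1$, and define
\[
u \colonequals \frac{1}{f^n-a_1} \qquad\textup{and}\qquad u_1 \colonequals u-\frac{1}{a_2-a_1}.
\]
The annulus $|\pi_{n+1}|<|z|<1$ contains no element of $L_{n+1}$, so $f^n$ omits $a_1$ and $a_2$ on it.
Thus $u$ has no pole on the annulus, and $u_1$ has neither a zero nor a pole on it.

The reduction of $f^n-a_1$ vanishes to order $\delta^n$ at $0$, so $\|u\|_{0,r}=r^{-\delta^n}$ for all $r<1$ sufficiently close to $1$.
Hence the coefficient of $z^{-\delta^n}$ in the Laurent expansion of $u$ has absolute value $1$.
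Also, since $|a_2-a_1|<1$, we have $\|u_1\|_{0,r}=|a_2-a_1|^{-1}$ for $r$ sufficiently close to~$1$.
As $\|u_1\|_{0,r}$ is a monomial in $r$, this equality holds whenever $|\pi_{n+1}|<r<1$.
For all such $r$, we obtain
\[
r^{-\delta^n} \le \|u\|_{0,r} \le |a_2-a_1|^{-1}.
\]
Letting $r \to |\pi_{n+1}|$ gives $\log(1/|\pi_{n+1}|) \le \delta^{-n}\log(1/|a_2-a_1|)$.
So in this case the ramification index grows exponentially.
\end{proof}

\subsection{Basins of Cantor type}

\begin{theorem}\label{T:Cantor}
If $f$ has an attracting fixed point with a basin of Cantor type, and $J$ contains a nonclassical point, then the ramification index of $L_n/L$ is at least $cn$ for some $c>0$ and all $n$.
\end{theorem}

\begin{proof}
We may assume that the fixed point is $\infty$.
Let $\Omega$ be the component of $\Berk \setminus J$ containing it.
The intersection of the arcs $[\infty,\xi]$ for $\xi \in J$ is an arc $[\infty,\zeta]$, and $\zeta \ne \infty$ because $J$ avoids a neighborhood of $\infty$.
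Let $U_0$ be the direction at $\zeta$ containing $\infty$.
It is disjoint from $J$, so $U_0 \subseteq \Omega$.
If $\zeta \in J$, then $\Omega=U_0$ has only one boundary point, contrary to the hypothesis.
Thus $\zeta \in \Omega$.
So the orbit of $\zeta$ converges to $\infty$, and in particular $\zeta$ is not periodic.

If the compact set $J$ were contained in a single direction at $\zeta$, then the arcs $[\infty,\xi]$ would have a common point beyond $\zeta$.
So $J$ meets two distinct directions $U_1,U_2 \ne U_0$ at $\zeta$.
By Theorem~\ref{T:background}\eqref{I:Julia}, these contain iterated preimages $a_1$ and $a_2$ of $a$.
Choose $m$ such that $a_1,a_2 \in \bigcup_{i \le m} f^{-i}(a)$.

Let $\eta \in J$ be nonclassical, and let $j \ge 0$.
The connected set $f^j([\infty,\eta])$ contains $\infty$ and the point $f^j(\eta) \in J$, so it contains $\zeta$.
Let $\xi_j$ be the first point of the arc $[\infty,\eta]$, starting from $\infty$, such that $f^j(\xi_j)=\zeta$.
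The points $\xi_j$ have three properties.
\begin{itemize}
\item
They are distinct.
Indeed, if $\xi_i=\xi_j$ with $i<j$, then $f^{j-i}(\zeta)=\zeta$.
\item
They lie on an arc of finite length $t$.
Indeed, choose an open Berkovich disk $V$ around $\infty$ with $f(V) \subseteq V$ and $\zeta \notin V$.
Then $\xi_j \in [\infty,\eta] \setminus V$, and both ends of this arc are nonclassical.
\item
Three directions at $\xi_j$ meet $\PP^1(L_{m+j})$.
Indeed, $f^j([\infty,\xi_j))$ is connected, contains $\infty$, and avoids $\zeta$, so it lies in $U_0$.
Hence $f^j_*$ maps the direction at $\xi_j$ containing $\infty$ to $U_0$.
By Theorem~\ref{T:background}\eqref{I:directions}, two other directions map to $U_1$ and $U_2$, and these contain points of $f^{-j}(a_1)$ and $f^{-j}(a_2)$.
\end{itemize}
Applying Lemma~\ref{L:vertices} over $L_{m+n}$ to the points $\xi_0,\ldots,\xi_n$ gives $n\log(1/|\pi_{m+n}|) \le t$.
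This holds for all $n$, so the ramification index grows at least linearly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:local}]
Let $b$ and $\Omega$ be as in Theorem~\ref{T:background}\eqref{I:components}.
If $\Omega$ is a basin of Cantor type, apply Theorem~\ref{T:Cantor}.
Otherwise, the boundary of $\Omega$ contains a periodic point of type~II.
This point lies in $J$, so Theorem~\ref{T:type II} applies.
\end{proof}

\section{Number fields}\label{S:global}

Let $K$, $f$, and $v$ be as in Theorem~\ref{T:main}.
Embed $\Kbar$ in $C=\C_p$ by a place above $v$.
There is a canonical $f$-invariant probability measure $\mu$ on $\Berk$ with the following properties; see \cite{FRL} for (i) and~(ii), and \cite[Chapter~10]{BR} for~(iii).
\begin{enumerate}[\upshape (i)]
\item The measure $\mu$ is ergodic, and its support is $J$.
\item If $a$ is nonexceptional, then the uniform probability measures on the multisets $f^{-n}(a)$ converge weakly to $\mu$.
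\item If $\alpha_1,\alpha_2,\ldots \in \PP^1(\Kbar)$ are distinct and $\hat h_f(\alpha_n) \to 0$, then the uniform probability measures on their $\Gal(\Kbar/K)$-orbits converge weakly to $\mu$.
\end{enumerate}
Given $D \ge 1$, let $X_D$ be the set of points of $\PP^1(C)$ of degree at most $D$ over $K_v$.

\begin{lemma}\label{L:measure zero}
If probability measures $\mu_n$ on $\Berk$ converge weakly to $\mu$, then $\mu_n(X_D) \to 0$.
\end{lemma}

\begin{proof}
The field $K_v$ has only finitely many extensions of degree at most $D$ in $C$.
Let $L$ be their compositum, and let $X=\PP^1(L)$.
Then $X$ is compact and contains $X_D$.
Since $X \subseteq f^{-1}(X)$ and $\mu$ is invariant, these two sets differ by a null set.
By ergodicity, $\mu(X)$ is $0$ or $1$.
If $\mu(X)=1$, then $J \subseteq X$, contradicting Corollary~\ref{C:nonclassical}.
So $\mu(X)=0$.
Since $X$ is closed, $\limsup \mu_n(X) \le \mu(X)=0$.
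\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Take $L=K_v$, so that $L_n$ is a completion of the Galois extension $K_n/K$ above $v$.
\begin{enumerate}[\upshape (a)]
\item
Combine Corollary~\ref{C:nonclassical} with Theorem~\ref{T:local}.
\item
The group $\Gal(L_{n+1}/L_n)$ embeds in a product of copies of the symmetric group $S_d$, so its order is prime to $p$.
Thus $L_n/L$ is Galois and tamely ramified, and its inertia group embeds in $k_n^\times$.
If $\#k_n$ were bounded, then $[L_n:L]$ would be bounded too, contradicting~\eqref{I:linear}.
\item
Apply Lemma~\ref{L:measure zero} to the measures in~(ii).\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:heights}]
We use equidistribution as in \cite{FM} and \cite{Pottmeyer}.
If no such $\epsilon$ exists, then there are distinct points $\alpha_n$ with $\hat h_f(\alpha_n) \to 0$ whose Galois orbits are contained in $X_D$.
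The measures in~(iii) then give $X_D$ mass $1$, contradicting Lemma~\ref{L:measure zero}.
\end{proof}

\section{Examples}\label{S:examples}

Over $\C$, the Julia set of a postcritically finite map is connected.
Our first example shows that over $\C_p$ such a map can have a basin of Cantor type.
So Corollary~\ref{C:nonclassical} cannot be proved by ruling out these basins.

\begin{example}\label{E:Cantor}
Let $\omega \in \C_3$ be a primitive cube root of unity, and let
\[
u(z) \colonequals 1-(1-z^3)^2, \qquad f(z) \colonequals \frac{u(z)+\omega}{1+\omega u(z)}.
\]
The critical points of $f$ are $0$, $\infty$, $1$, $\omega$, and $\omega^2$.
We have $f(0)=\omega$ and $f(\infty)=\omega^2$, and the other three map to the fixed point $1$.
So $f$ is postcritically finite.
Also,
\[
f(z)-1=\frac{(\omega-1)(1-z^3)^2}{1+\omega u(z)},
\]
and the denominator reduces to $-(1+(1-z)^2)^3$.
Let $U_1$ and $U_2$ be the directions at $\zeta(0,1)$ corresponding to the two roots of this polynomial in $\F_9$.
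On the connected set $Y \colonequals \Berk \setminus (U_1 \cup U_2)$, we have $|f-1| \le |\omega-1|<1$.
Where $|z-1|<1$, we have $|f-1| \le |\omega-1|\,|z-1|$.
So $Y$ lies in the component $\Omega$ of $\Berk \setminus J$ containing $1$.

Each $U_i$ contains a pole of $f$, so the connected set $f(U_i \cup \{\zeta(0,1)\})$ contains $\infty$.
Its boundary is contained in $\{f(\zeta(0,1))\}$, since it is compact and $f$ is an open map.
Hence $f(U_i)$ contains the direction at $f(\zeta(0,1))$ containing $\infty$.
This direction contains $U_1 \cup U_2$, and so it contains $J$.
Thus both $U_1$ and $U_2$ meet $J$.
Therefore $\Omega$ is not a disk, so it is of Cantor type.
\end{example}

\begin{example}\label{E:sharp}
Let $L=\Q_2$ and $f(z)=z^2+z$ and $a=0$; this is conjugate to \cite[Example~5.3]{AHPW}.
Since $f$ has good reduction, $J=\{\zeta(0,1)\}$.
The reduction of $f$ has derivative $1$, so $L_n/L$ is unramified.
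The reduction of $f^{2^j}$ is $z^{2^{2^j}}+z$, so $[L_n:L] \le 2^j$ whenever $n \le 2^j$.
Hence $[L_n:L]<2n$ for all $n \ge 1$.
\end{example}

\begin{example}\label{E:real}
Theorem~\ref{T:main} does not extend to real places.
Let $K=\Q$ and $f(z)=z^2-2$ and $a=0$.
Then $f$ is postcritically finite and $f^{-1}([-2,2])=[-2,2]$, so $K_\infty$ is totally real.
\end{example}

\end{document}
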